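\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title{Sums of squares on normal real surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The main result is a criterion for sums of squares: Let $V$ be a normal real affine surface whose ring $B$ of bounded regular functions contains a non-constant element. Then every nonnegative regular function on $V$ is a sum of squares if and only if all real points of $\Spec B$ are split and all non-real points are multiplicative. A real point is split essentially if its fibre in a suitable completion of $V$ is a rational configuration of real projective lines. A non-real point is multiplicative if the local sections of the square of any line bundle are sums of products. The criterion also decides when the order defined by the sums of squares is archimedean and localizable. The applications concern compact normal surfaces, normal surface singularities of arbitrary embedding dimension, cylinders and conic bundles over compact curves, and unbounded regions in the plane.
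\end{abstract}

\section{Introduction}

Let $V$ be a real affine variety with Zariski dense real points. Its coordinate ring $\RR[V]$ has a smallest order that makes it a partially ordered ring, the one whose positive elements are the sums of squares. By the representation theorems in \cite{schoetz}, this ordered ring is a ring of real-valued functions precisely if it is archimedean and localizable. To decide when that happens is to answer Hilbert's question \cite{hilbert} for $V$: is every nonnegative element of $\RR[V]$ a sum of squares? If so, we say that $V$ has the \emph{sums of squares property}. The following is known:
\begin{itemize}
\item The property always fails in dimension at least three \cite{sch00}, and the curves that have it are classified \cite{sch03,plaumann}.
\item A nonsingular surface has it if $V(\RR)$ is compact \cite{sch06}, and does not have it if all its divisors at infinity are real \cite{sch00}.
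\item Marshall proved the analogous statement for a strip in the plane \cite{marshall}. Scheiderer and Wenzel \cite{sw} asked whether the cylinder over any nonsingular compact curve has the property. They proved this for the circle, and for arbitrary curves they treated functions with finitely many zeros.
\item The surface germs in $\RR^3$ with the corresponding local property were listed by Ruiz and Fernando \cite{ruiz,fernando}.
\end{itemize}
So only dimension two remains, and there the general results are restricted to nonsingular surfaces at the two extremes of behaviour at infinity.

The answer depends on more than the complex geometry. The compact surfaces
\[
x^2+y^2=z^3-z^4\qquad\text{and}\qquad y^2-x^2=z^3-x^4-z^4
\]
each have just one singular point, the origin, and over $\CC$ both are of type $A_2$. On the first surface $z$ is nonnegative, but it is not a sum of squares because it does not vanish to second order at the origin. The second surface has the sums of squares property by Theorem~\ref{thm:compact}. The difference is that the two exceptional curves of the resolution are conjugate in the first case and real in the second.

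We will see that the same distinction governs the behaviour at infinity. Let $V$ be a normal surface and $B$ the ring of elements of $\RR[V]$ that are bounded on $V(\RR)$. A suitable nonsingular partial completion of $V$ is projective over $\Spec B$. If $B\neq\RR$, then the main Theorem~\ref{thm:main} shows that the following are equivalent:
\begin{itemize}
\item $V$ has the sums of squares property.
\item Every real point of $\Spec B$ is split and every non-real closed point is multiplicative.
\end{itemize}
These are conditions on the fibres over $\Spec B$, see Definition~\ref{def:split}. The theorem contains the results of \cite{sch06} on compact nonsingular surfaces and of \cite{marshall} on the strip, and it answers the question of \cite{sw} affirmatively. The method also classifies the normal surface singularities with the local sums of squares property, in any embedding dimension. Surfaces with $B=\RR$ are not covered, and Remark~\ref{rem:constant} says which of them remain undecided here.

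The proof draws on several earlier ideas. The completions are those of Plaumann and Scheiderer \cite{ps}. Patching local representations by a partition of unity is part of Marshall's proof \cite{marshall}. The treatment of extreme functionals in Proposition~\ref{prop:local} adapts an argument of Blekherman, Smith and Velasco \cite{bsv} and combines it with Lipman's theory of rational singularities \cite{lipman}. Proposition~\ref{prop:necessary} is a real counterpart of Cutkosky's characterization of rational singularities by products of complete ideals \cite{cutkosky}.

Section~\ref{sec:prelim} collects the results that we quote, and Section~\ref{sec:models} constructs the fibration over $\Spec B$. In Section~\ref{sec:positive} we prove a Positivstellensatz for strictly positive sections of line bundles. Section~\ref{sec:mult} derives the restrictions that the sums of squares property puts on the fibres. These two parts are combined in Section~\ref{sec:main}, and Section~\ref{sec:app} contains the applications.

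\section{Preliminaries}\label{sec:prelim}

Varieties and line bundles are defined over $\RR$ unless stated otherwise. Throughout, $V$ is an integral normal affine surface that has a nonsingular real point.

Let $R$ be a partially ordered commutative ring with positive cone $R^+$. It is \emph{archimedean} if $kr+s\in R^+$ for all $k\in\NN$ implies $r\in R^+$. It is \emph{localizable} if every $r\in R$ satisfies $-s\le r\le s$ for some $s\in1+R^+$ with the property that $sr'\in R^+$ implies $r'\in R^+$. By \cite[Sec.~7.1]{schoetz}, an archimedean localizable ring with a countable cofinal subset has an order embedding into a ring of real-valued functions.

A prime divisor $C$ on a nonsingular surface is \emph{real} if it has infinitely many real points. In this case nonnegative rational functions have even order along $C$, and
\begin{equation}\label{eq:order}
\ord_C\Bigl(\sum\nolimits_i p_i^2\Bigr)=2\min\nolimits_i\ord_C(p_i)
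\end{equation}
for all rational functions $p_i$. A \emph{real blow-up} is a finite sequence of blow-ups of nonsingular real points. Its exceptional curves are real. A non-real prime divisor can have real points only among its singular points, so after a suitable real blow-up it has none. For a line bundle $L$, the sign of a section of $L^2$ at a real point is well defined.

We will use four published results:
\begin{itemize}
\item (Schm\"udgen \cite{schmuedgen}.) If $W$ is an affine variety with $W(\RR)$ compact, then every element of $\RR[W]$ that is strictly positive on $W(\RR)$ is a sum of squares.
\item (Zariski \cite{zariski}, see also \cite{ps}.) The ring of regular functions on a normal surface is finitely generated.
\item (Lipman \cite[Thm.~12.1]{lipman}.) Let $Y$ be proper over a noetherian local ring, with fibres of dimension at most one and $H^1(Y,\OO)=0$. Then a line bundle of nonnegative degree on all curves in the closed fibre is generated by its sections.
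\item (Wilson, see \cite[Thm.~2.3.9]{lazarsfeld}.) For a nef and big divisor $\eta$ on a projective variety there is an effective divisor $G$ such that $n\eta-G$ is base point free for all large $n$.
\end{itemize}

Now consider a projective morphism with connected fibres from a nonsingular surface to a curve or a surface. Let $\Theta$ be a union of components of one fibre, not the whole fibre if the base is a curve. Then the intersection form on $\Theta$ is negative definite. If a rational section of $L$ is regular near this fibre except for a polar divisor $\Phi$ supported on $\Theta$, then
\begin{equation}\label{eq:poles}
L\cdot\Phi+\Phi^2\ge0 .
\end{equation}
So there are only finitely many possibilities for $\Phi$, and $\Phi=0$ if $L$ has degree zero on all components of $\Theta$.

\section{The spectrum of the bounded functions}\label{sec:models}

Write $B$ for the ring of elements of $\RR[V]$ that are bounded on $V(\RR)$, and $W:=\Spec B$. We assume $B\neq\RR$.

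\begin{definition}
A \emph{model} of $V$ is a nonsingular projective surface $X$ that contains the complement $V^\circ$ of a finite subset of $V$ as an open subset, such that $D:=X\setminus V^\circ$ is a divisor and the following holds:
\begin{enumerate}
\item The union $D_0$ of the non-real components of $D$ has no real points. We write $X^\circ:=X\setminus D_0$.
\item The natural map from $V^\circ$ to $W$ extends to a projective morphism $\pi\colon Y\to W$ on an open set $Y$ with $X^\circ\subseteq Y\subseteq X$.
\item The non-real components of the fibres over real points of $W$ have no real points.
\end{enumerate}
For a line bundle $L$ on $X$ we write $\Gamma(L):=H^0(X^\circ,L)$.
\end{definition}

A real blow-up of a model is again a model, after removing the centres from $V^\circ$.

\begin{lemma}\label{lem:model}
Models exist. For every model, $B=\Gamma(\OO)$ is finitely generated and normal, and $\pi_*\OO_Y=\OO_W$. So either $\pi$ is birational or $W$ is a nonsingular curve. The set $D_0\cap Y$ is a union of components of fibres, and it contains no whole fibre if $W$ is a curve. All $B$-modules $\Gamma(L)$ are finitely generated.
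\end{lemma}

\begin{proof}
Start with any nonsingular projective completion of the nonsingular locus of $V$ with divisorial boundary, and achieve the first condition by a real blow-up. We have $\OO(V^\circ)=\RR[V]$ by normality. As $X(\RR)$ is compact, an element of $\RR[V]$ is bounded if and only if it has no pole along a real component of $D$. Therefore $B=\Gamma(\OO)$, which is normal and is finitely generated by Zariski's theorem. After blowing up points of $D_0$, the map to a projective closure of $W$ is a morphism, and we let $Y$ be the preimage of $W$. From $B\subseteq\OO(Y)\subseteq\OO(X^\circ)=B$ we get $\pi_*\OO_Y=\OO_W$. Only finitely many fibres violate the third condition, so another real blow-up yields a model.

Assume that a component $C$ of $D_0$ meets $Y$ and is not mapped to a point. We construct a regular function on $Y\setminus C$ that is not in $B$, which contradicts $B=\Gamma(\OO)$. If $W$ is a curve, then $\pi_*\OO(nC)$ has rank greater than one for large $n$, which suffices. If $\pi$ is birational, take a rational function on $W$ whose only pole is $\pi(C)$. Multiply it by a high power of an element of $B$ that vanishes at the points with one-dimensional fibre but not along $\pi(C)$. The product has the required property.

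Similarly, if $W$ is a curve and $D_0$ contains the fibre over $w$, then a function on $W$ with its only pole at $w$ gives a contradiction. Finally, \eqref{eq:poles} shows that $\Gamma(L)=H^0(Y,L(\Phi))$ for some divisor $\Phi$ supported on $D_0$, and this module is finitely generated.
\end{proof}

For a closed point $w$ of $W$ we write $Z_w:=\pi^{-1}(w)$ and $Y_w:=Y\times_W\Spec B_w$. The localization of $\Gamma(L)$ at $w$ is $\Gamma(L)_w$, and $\Gamma(L)_w^2$ denotes the submodule of $\Gamma(L^2)_w$ generated by all products.

\begin{definition}\label{def:split}
A real point $w$ of $W$ is \emph{split} if the following holds:
\begin{enumerate}
\item $Z_w$ has a real point and $H^1(Y_w,\OO)=0$.
\item The non-real components of $Z_w$, if there are any, can be blown down to nonsingular points. Each of them that is not contained in $D$ is the exceptional curve of the first blow-up of one of these points.
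\end{enumerate}
A non-real closed point $w$ of $W$ is \emph{multiplicative} if $\Gamma(L)_w^2=\Gamma(L^2)_w$ for all line bundles $L$ on $X$.
\end{definition}

A split point stays split under real blow-ups of the model. The same is true for multiplicative points, because real blow-ups do not affect their fibres. The conditions clearly hold at all points over which $\pi$ is an isomorphism. If $W$ is a curve, they also hold at all points with a smooth fibre of genus zero, provided that this fibre has a real point when $w$ is real.

\section{Strictly positive sections}\label{sec:positive}

The first step is a statement about a single fibre.

\begin{proposition}\label{prop:local}
Let $(R,\mm)$ be a noetherian local $\RR$-algebra with residue field $\RR$. Let $Y$ be a regular integral two-dimensional scheme, projective over $R$ with fibres of dimension at most one, such that $H^0(Y,\OO)=R$ and $H^1(Y,\OO)=0$. Assume that the closed fibre $Z$ is a point, or that its components are real curves except for some conjugate pairs of pairwise disjoint $(-1)$-curves.

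Let $L$ be a line bundle, write $M_n:=H^0(Y,L^n)$, and let $e_1,\dots,e_r$ generate $M_1$. If $f\in M_2$ is strictly positive on $Z(\RR)$, then $M_2=M_1^2$ and there is a positive definite real matrix $S$ such that
\[
f-\sum\nolimits_{i,j}S_{ij}e_ie_j\in\mm M_2 .
\]
\end{proposition}

\begin{proof}
If $L$ has degree $-j<0$ on one of the non-real $(-1)$-curves $C$, then all sections of $L^n$ vanish to order at least $nj$ along $C$ and its conjugate $\bar C$. Replacing $L$ by $L(-jC-j\bar C)$ changes neither the modules $M_n$ nor the positivity of $f$. So we can assume that $L$ has nonnegative degree on the non-real components. On the real components this holds because $f$ does not vanish there. By Lipman's theorem, $L$ is generated by $M_1$. In particular $H^1(Y,L^n)=0$ for all $n\ge0$.

Let $K\subseteq M_1$ be a submodule whose elements have no common zero in $Z(\CC)$. As $\dim Z\le 1$, two general elements of $K$ already generate $L$. They give exact sequences
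\[
0\to L^{n-1}\to L^n\oplus L^n\to L^{n+1}\to0,
\]
and therefore
\begin{equation}\label{eq:koszul}
K M_n=M_{n+1}\qquad\text{for all }n\ge1 .
\end{equation}
For $K=M_1$ this shows that $M_2=M_1^2$ and that $\bigoplus_n M_n$ is generated in degree one. Consequently the morphism $\varphi\colon Y\to\PP(M_1)$ has geometrically connected fibres.

Every real point in the image of $Z(\CC)$ under $\varphi$ is the image of a real point. Indeed, its fibre is connected and invariant under conjugation. So this fibre is either a real point or a union of components of $Z$. In the second case it contains a real component, because the non-real ones are pairwise disjoint and not invariant.

Let $\Sigma$ be the cone of sums of squares in the finite-dimensional space $M_2/\mm M_2$. The map $S\mapsto\sum S_{ij}e_ie_j$ from the real symmetric matrices to this space is surjective and maps the positive semidefinite cone onto $\Sigma$. So it maps the positive definite matrices onto the interior of $\Sigma$, and we have to show that $f$ lies in this interior. The dual cone $\Sigma^*$ is closed and contains no line. It therefore suffices to show $\ell(f)>0$ for every $\ell\neq0$ on an extreme ray of $\Sigma^*$.

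The kernel $K\subseteq M_1$ of the positive semidefinite form $(e,e')\mapsto\ell(ee')$ is a submodule, and $\ell(KM_1)=0$. By \eqref{eq:koszul}, the elements of $K$ have a common zero $z\in Z(\CC)$. Trivialize $L$ at $z$ and put $\ell_\lambda(g):=\operatorname{Re}(\lambda g(z))$ for $\lambda\in\CC$ and $g\in M_2$. The kernel of the bilinear form belonging to $\ell_\lambda$ contains $K$, so $\ell\pm\epsilon\ell_\lambda\in\Sigma^*$ for small $\epsilon>0$. By extremality, every $\ell_\lambda$ is a multiple of $\ell$.

Thus evaluation at $z$ is a nonzero complex multiple of the real functional $\ell$ on $M_2$. Applying this to products shows that $\varphi(z)$ is real. Hence $\varphi(z)=\varphi(z')$ for some $z'\in Z(\RR)$, and $\ell$ is a real multiple of the evaluation at $z'$. This multiple is positive because $\ell$ is nonnegative on squares, so $\ell(f)>0$.
\end{proof}

The matrix $S$ occurs linearly in this statement, which makes it possible to patch.

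\begin{theorem}\label{thm:strict}
Let $X$ be a model for which all real points of $W$ are split and all non-real closed points are multiplicative. Let $L$ be a line bundle on $X$. Then every $f\in\Gamma(L^2)$ that is strictly positive on $X(\RR)$ is a sum of squares of elements of $\Gamma(L)$.
\end{theorem}

\begin{proof}
The set $W(\RR)=\pi(X(\RR))$ is compact. Fix generators $e_1,\dots,e_r$ of $\Gamma(L)$ and write $q(S):=\sum S_{ij}e_ie_j$ for a symmetric matrix $S$ over $B$.

For $w\in W(\RR)$, blow down the non-real components of $Z_w$ that lie in $D$. As $w$ is split, the result satisfies the assumptions of Proposition~\ref{prop:local} over $B_w$. The bundle $L$ extends uniquely over the new nonsingular points, and the sections of its powers are the modules $\Gamma(L^n)_w$. So $q$ is surjective onto $\Gamma(L^2)$ after localization at any real point. This also holds at the non-real points by assumption, so $q$ is surjective.

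Proposition~\ref{prop:local} further gives a positive definite real matrix $S$ with $f-q(S)\in\mm_w\Gamma(L^2)$. By surjectivity we can add to $S$ a symmetric matrix with entries in $\mm_w$ and obtain a matrix $S_w$ over $B$ with $q(S_w)=f$. It is positive definite on a neighbourhood of $w$ in $W(\RR)$.

Choose a finite cover of $W(\RR)$ by such neighbourhoods and a subordinate continuous partition of unity. Approximate the latter uniformly by elements $\theta_w\in B$ with $\sum_w\theta_w=1$. If the approximation is good enough, then $S:=\sum_w\theta_wS_w$ is positive definite on all of $W(\RR)$. Moreover, $q(S)=f$.

Take $\epsilon>0$ such that $S-2r\epsilon I$ is still positive definite on $W(\RR)$. By approximating its continuous square root we find a matrix $A$ over $B$ such that all entries of $F:=S-2r\epsilon I-A^{T}A$ have absolute value less than $\epsilon$ on $W(\RR)$. Then
\begin{align*}
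f={}&\sum_k\Bigl(\sum_iA_{ki}e_i\Bigr)^2+\sum_i\bigl((r+1)\epsilon+F_{ii}\bigr)e_i^2\\
&+\sum_{i<j}\Bigl(\frac{\epsilon+F_{ij}}2(e_i+e_j)^2+\frac{\epsilon-F_{ij}}2(e_i-e_j)^2\Bigr).
\end{align*}
All coefficients here are strictly positive on $W(\RR)$, so they are sums of squares in $B$ by Schm\"udgen's theorem.
\end{proof}

\section{Products of sections}\label{sec:mult}

We turn to necessary conditions. The sums of squares property first has to be transferred from functions to sections.

\begin{lemma}\label{lem:sections}
Assume that $V$ has the sums of squares property. Let $X$ be a model and $L$ a line bundle on $X$. Then every $f\in\Gamma(L^2)$ that is nonnegative on $X(\RR)$ is a sum of squares of elements of $\Gamma(L)$.
\end{lemma}

\begin{proof}
First, $V(\RR)$ has no isolated point $p$. Otherwise embed $V$ in an affine space and take a linear polynomial $g\in\mm_p\setminus\mm_p^2$. For large $c$, the function $g+c\|x-p\|^2$ is nonnegative on $V(\RR)$. It is then a sum of squares of elements of $\mm_p$, which contradicts $g\notin\mm_p^2$. So $V^\circ(\RR)$ is dense in $V(\RR)$.

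As $V^\circ$ is quasi-affine, $L^{-1}$ is very ample on it. By Bertini's theorem, $L^{-1}$ has a section over $V^\circ$ whose zero divisor is prime and passes through a given real point, where it is nonsingular. Its closure $C$ is a real prime divisor, and $L\cong\OO(\Lambda-C)$ with $\Lambda$ supported on $D$.

Under this identification, $f$ is a nonnegative element of $\OO(V^\circ)=\RR[V]$. So $f=\sum p_i^2$ with $p_i\in\RR[V]$. Applying \eqref{eq:order} to $C$ and to the real components of $D$ shows that $p_i\in\Gamma(L)$.
\end{proof}

We call a line bundle $L$ on a model \emph{admissible at $w$} if $\Gamma(L)$ generates $L$ at the real points of $Z_w$ and on the generic fibre of $\pi$.

\begin{lemma}\label{lem:products}
Assume that $V$ has the sums of squares property and let $X$ be a model. Then $Z_w$ has a real point for every $w\in W(\RR)$. If $L$ is admissible at a closed point $w$, then $\Gamma(L)_w^2=\Gamma(L^2)_w$.
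\end{lemma}

\begin{proof}
Let $w$ be real and let $v$ be the sum of the squares of generators of $\mm_w$. If $Z_w(\RR)$ is empty, then $v-\epsilon$ is nonnegative on the compact set $X(\RR)$ for some $\epsilon>0$. It is a sum of squares in $B$ by Lemma~\ref{lem:sections}, but its value at $w$ is negative. This proves the first claim.

Now let $L$ be admissible at $w$ and let $e_1,\dots,e_r$ generate $\Gamma(L)$. Their common real zeros lie in finitely many fibres, all different from $Z_w$. Choose $u\in B$ that vanishes on these fibres but not at $w$. For $f\in\Gamma(L^2)$, the \L ojasiewicz inequality gives $k\in\NN$ and $c>0$ such that $u^kf+c\sum e_i^2$ is nonnegative on $X(\RR)$. By Lemma~\ref{lem:sections} this section is a sum of squares, so $f\in\Gamma(L)_w^2$.
\end{proof}

This purely algebraic consequence already determines the real fibres. We record exactly which line bundles are needed, for later use in Theorem~\ref{thm:germs}.

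\begin{proposition}\label{prop:necessary}
Let $X$ be a model, $H$ a very ample divisor on $X$, and $w\in W(\RR)$ a point with $Z_w(\RR)\neq\emptyset$. Assume that
\begin{equation}\label{eq:Q}
\Gamma(L)_w^2=\Gamma(L^2)_w
\end{equation}
holds, on every real blow-up of $X$ with centres over $w$, for all line bundles $L=\OO(kH+\Lambda)$ that are admissible at $w$, where $k\in\NN$ and $\Lambda$ is supported on the fibre over $w$. Then $w$ is split.
\end{proposition}

\begin{proof}
We can assume that $Z_w$ is a curve. Let $\Theta$ be the union of its non-real components. It has no real points, so $\Theta\neq Z_w$ and $\Theta$ is negative definite.

\emph{Step 1: $\Theta$ can be contracted.} After replacing $H$ by a multiple, there is an effective divisor $\Phi$ supported on $\Theta$ such that $\eta:=H+\Phi$ has degree zero on all components of $\Theta$. This divisor has positive degree on all other curves, so it is nef and big. Its multiples are generated by sections outside $\Theta$, so they are admissible at $w$. By \eqref{eq:poles}, $\Gamma(\OO(n\eta))_w=H^0(Y_w,\OO(n\eta))$.

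Let $\mathfrak b_n$ be the base ideal of this module on $Y_w$. From \eqref{eq:Q} we get $\mathfrak b_{2^j}=\mathfrak b_1^{2^j}$ for all $j$. By Wilson's theorem these ideals all contain a fixed nonzero ideal, so $\mathfrak b_1$ is trivial by Krull's intersection theorem. Hence $\eta$ defines a birational morphism $\sigma\colon Y_w\to Y'$ that contracts exactly $\Theta$. Here $Y'$ is normal and projective over $B_w$, and $\eta$ comes from an ample divisor on $Y'$, also denoted by $\eta$. All components of the closed fibre of $Y'$ are real.

\emph{Step 2: $H^1(Y',\OO)=0$.} Consider pairs $(Y_1,L)$ where $Y_1$ is a real blow-up of $Y'$ with centres not over $\sigma(\Theta)$, and $L$ is a positive multiple of $\eta$ twisted by exceptional curves of this blow-up. Call such a pair \emph{good} if $L$ is generated by its sections and $H^1(Y_1,L)=0$. For a good pair, \eqref{eq:Q} says that $H^0(Y_1,L^2)$ is generated by products of sections of $L$. Large multiples of $\eta$ on $Y'$ are good.

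Let $(Y_1,L)$ be good and let $e$ be a section of $L$ whose zero divisor $\Delta$ contains no component of the closed fibre. Let $z$ be a real point of the closed fibre, not over $\sigma(\Theta)$, at which $\Delta$ is nonsingular. Blow up $z$ and write $E$ for the exceptional curve. We claim that $L(-E)$ is good again.

Since $z$ is not a base point of $L$, the group $H^1$ of $L(-E)$ vanishes. As a section of $L(-E)$, $e$ vanishes exactly on the strict transform of $\Delta$, which is isomorphic to $\Delta$. So a base point of $L(-E)$ would give a complex subscheme $\xi\subseteq\Delta$ of length two, containing $z$, on which the sections of $L$ span a space of dimension one. By \eqref{eq:Q}, the sections of $L^2$ would then also span a space of dimension one on $\xi$. However, $H^0(Y_1,L^2)\to H^0(\Delta,L^2)$ is surjective because $H^1(Y_1,L)=0$, and $\Delta$ is finite over $B_w$, hence affine. So the sections of $L^2$ span a space of dimension two on $\xi$. This proves the claim.

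If $L$ has positive degree on a component of the closed fibre of $Y'$, then the claim applies to a general real point $z$ of this component and a general section $e$ that vanishes at $z$. Doing so lowers the degree on this component by one. After finitely many steps we have a good pair $(Y_1,L)$ such that $L$ has degree one on exceptional curves $E_1,\dots,E_d$ and degree zero on all other components.

The zero divisor $\Delta$ of a general section now meets the closed fibre transversally, in one real point on each $E_j$. The completion of $H^0(\Delta,L)$ is thus isomorphic to $\prod_{j=1}^d\RR[[t_j]]$. Given $k_1,\dots,k_d\ge0$, apply the claim $k_j$ times along the $j$-th branch of $\Delta$. The resulting bundle has no base points, so $L$ has a section that vanishes to order exactly $k_j$ on the $j$-th branch for every $j$. It follows that the image of $H^0(Y_1,L)$ is dense in $\prod_j\RR[[t_j]]$. By Nakayama's lemma, $H^0(Y_1,L)\to H^0(\Delta,L)$ is surjective. Its cokernel is $H^1(Y_1,\OO)=H^1(Y',\OO)$, because $H^1(Y_1,L)=0$.

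\emph{Step 3: $Y'$ is nonsingular.} Let $C$ be a component of the closed fibre of $Y'$ and $\pp$ its ideal sheaf. Step~2 implies $H^1(C,\OO_C)=0$, so $C$ is a nonsingular rational curve. For large $k$, the sheaves $\pp(k\eta)$ and $\pp^{(2)}(2k\eta)$ are generated by their sections, where $\pp^{(2)}$ is the symbolic square.

On $X$ put $L:=\OO(k\eta-C+\Phi')$, where $\Phi'$ is supported on $\Theta$ and has sufficiently large coefficients. Then $\Gamma(L)_w$ and $\Gamma(L^2)_w$ are the modules of sections of these two sheaves, and $L$ is admissible at $w$. So \eqref{eq:Q} gives $\pp^{(2)}=\pp^2$. Therefore $\pp/\pp^2$ is torsion-free of rank one on the nonsingular curve $C$, hence invertible. Thus $\pp$ is locally principal and $Y'$ is nonsingular along $C$.

Consequently $\sigma$ is a sequence of blow-ups of nonsingular points, which are non-real because $\Theta$ has no real points. In particular $H^1(Y_w,\OO)=H^1(Y',\OO)=0$.

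\emph{Step 4: The components of $\Theta$ outside $D$.} Let $C$ be such a component and $P:=\sigma(C)$. Write $\mathfrak a_j\subseteq\OO_{Y'}$ for the ideal of functions of order at least $j$ along $C$, so that $\mathfrak a_1=\mm_P$. Put $L:=\OO(k\eta-C+\Phi')$, where $k$ is large and $\Phi'$ has sufficiently large coefficients on the other components of $\Theta$. As $C\not\subseteq D_0$, the modules $\Gamma(L)_w$ and $\Gamma(L^2)_w$ consist of the sections of $\mathfrak a_1(k\eta)$ and $\mathfrak a_2(2k\eta)$. As in Step~3 we obtain $\mathfrak a_2=\mm_P^2$.

If $C$ were not the exceptional curve of the blow-up of $P$, then it would lie over a point of that curve. Since $P$ has residue field $\CC$, some element of $\mm_P\setminus\mm_P^2$ would then belong to $\mathfrak a_2$, a contradiction. So $w$ is split.
\end{proof}

\section{Nonnegative functions as sums of squares}\label{sec:main}

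It remains to deal with the zeros of a nonnegative function. This is where it matters that Theorem~\ref{thm:strict} holds for all line bundles on all models.

\begin{theorem}\label{thm:main}
Let $V$ be an integral normal real affine surface that has a nonsingular real point. Assume that its ring $B$ of bounded regular functions is not $\RR$, and let $X$ be any model of $V$. Then the following are equivalent:
\begin{enumerate}
\item Every element of $\RR[V]$ that is nonnegative on $V(\RR)$ is a sum of squares.
\item The ring $\RR[V]$, ordered by its sums of squares, is archimedean and localizable.
\item Every real point of $\Spec B$ is split and every non-real closed point is multiplicative.
\end{enumerate}
\end{theorem}

\begin{proof}
If (1) holds, then the order is the pointwise order on $V(\RR)$, which is archimedean and localizable. Conversely, assume (2). For generators $x_i$ of $\RR[V]$, the elements $n(1+\sum x_i^2)^n$ with $n\in\NN$ are cofinal. By the result from \cite{schoetz} quoted in Section~\ref{sec:prelim}, an element is a sum of squares as soon as all ring morphisms to $\RR$ are nonnegative on it. These morphisms are the evaluations at points of $V(\RR)$, so (1) holds.

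Next assume (1). All real points of $W$ are split by Lemma~\ref{lem:products} and Proposition~\ref{prop:necessary}. In particular, if $W$ is a curve, then the generic fibre of $\pi$ has genus zero. Let $w$ be a non-real closed point and $L$ a line bundle with $\Gamma(L^2)\neq0$. If $W$ is a curve, then $L$ has nonnegative degree on the generic fibre. So in either case $\Gamma(L)$ generates $L$ on the generic fibre, and $L$ is admissible at $w$. Lemma~\ref{lem:products} now shows that $w$ is multiplicative. This proves (3).

Finally, assume (3) and let $f\in\RR[V]\setminus\{0\}$ be nonnegative. Pass to a real blow-up of $X$ on which the non-real components of $\dv f$ have no real points. This model still satisfies (3). The real components of $\dv f$ have even multiplicities, so we can write
\[
\dv f=2\Lambda+N,
\]
where $\Lambda$ has only real components and $N$ has no real points. The divisor $N$ is effective on $X^\circ$, and $\Lambda$ is effective on $V^\circ$. Put $L:=\OO(-\Lambda)$. Then $\Gamma(L)\subseteq\RR[V]$, and $f$ is an element of $\Gamma(L^2)$ with zero divisor $N$. As such it is strictly positive on $X(\RR)$. By Theorem~\ref{thm:strict}, $f$ is a sum of squares of elements of $\Gamma(L)$.
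\end{proof}

\begin{remark}\label{rem:constant}
Suppose that $B=\RR$, and define $X$ and $D_0$ as in Section~\ref{sec:models}. If the intersection form on $D_0$ is negative definite, then all spaces $\Gamma(L)$ are finite-dimensional. By \eqref{eq:order}, sums of squares representations then obey degree bounds, and $V$ does not have the sums of squares property by \cite{sch05}. If some divisor supported on $D_0$ has positive square, then $B\neq\RR$. So the only normal surfaces not decided here are those for which $B=\RR$ and this form is negative semidefinite but not definite. This is the analogue for surfaces of the borderline sets of Mondal and Netzer \cite{mn}.
\end{remark}

\section{Applications}\label{sec:app}

The nonsingular case of Theorem~\ref{thm:compact}, the case of embedding dimension three in Theorem~\ref{thm:germs}, and the cases of the circle and the strip are known, as discussed in the introduction. We are not aware of earlier proofs of the remaining statements.

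\subsection{Compact surfaces}

We call a real singular point of $V$ \emph{split rational} if it is a rational singularity and all exceptional curves of its minimal resolution are real.

\begin{theorem}\label{thm:compact}
Assume that $V(\RR)$ is compact. Then $V$ has the sums of squares property if and only if all its real singular points are split rational and its local rings at all non-real singular points are factorial.
\end{theorem}

\begin{proof}
Here $W=V$, and we can choose a model for which $Y$ is a real blow-up of the minimal resolution. All exceptional curves lie in $D$. A split rational point is clearly split. Conversely, if a split point had non-real exceptional curves, then these would include a conjugate pair of disjoint $(-1)$-curves. On the minimal resolution their self-intersection would be negative and at least $-1$. So they would be disjoint $(-1)$-curves there as well, which is impossible.

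Now let $w$ be non-real and $A:=\OO_{V,w}$. The modules $\Gamma(L)_w$ run through all divisorial fractional ideals $I$ of $A$, and $\Gamma(L^2)_w$ is the reflexive hull of $I^2$. So $w$ is multiplicative if $A$ is factorial.

Conversely, if $w$ is multiplicative, then all powers $I^{2^j}$ are reflexive. They are therefore maximal Cohen--Macaulay modules of rank one, and their numbers of generators are bounded by the multiplicity of $A$. It follows that the blow-up of $I$ is finite over $A$. As $A$ is normal, $I$ is principal. The claim now follows from Theorem~\ref{thm:main}.
\end{proof}

\subsection{Surface singularities}

Let $p$ be a singular point of $V$ that is real and not isolated in $V(\RR)$, and let $\widehat A$ be the completion of $A:=\OO_{V,p}$. An element of $\widehat A$ is \emph{nonnegative} if it is nonnegative in all orderings of the field of fractions. As $\widehat A$ is normal, this is the same as nonnegativity on its real spectrum.

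\begin{theorem}\label{thm:germs}
Every nonnegative element of $\widehat A$ is a sum of squares if and only if $p$ is split rational.
\end{theorem}

\begin{proof}
Every ordering of the field of fractions of $\widehat A$ has its centre at a real point of the closed fibre of any resolution, and every such point occurs as a centre.

Let $p$ be split rational and $f\in\widehat A\setminus\{0\}$ nonnegative. Take the minimal resolution over $\widehat A$. Blow up real points of the closed fibre until all components of $\dv f$ are nonsingular at all such points. The components that pass through a real point then have formally real function fields, so their multiplicities are even. Let $2\Lambda$ be the corresponding part of $\dv f$ and put $L:=\OO(-\Lambda)$. Then $f$ is a section of $L^2$ that is strictly positive at the real points of the closed fibre, and all sections of $L$ lie in $\widehat A$. Proposition~\ref{prop:local} gives $f=\sum S_{ij}e_ie_j$ with a symmetric matrix $S$ over $\widehat A$ that is positive definite at $p$. By Hensel's lemma, $S=T^TT$ for some matrix $T$ over $\widehat A$. So $f$ is a sum of squares.

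For the converse we can assume that $V(\RR)$ is compact, by replacing $V$ with the complement of a quadric without real points in a normal projective closure. Choose the model as a resolution of this closure, as in Theorem~\ref{thm:compact}. Choose $H$ so that near $Z_p$ it is supported on $Z_p$. Then for every $L$ as in Proposition~\ref{prop:necessary}, $\Gamma(L)_p$ is the ideal of $A$ defined by lower bounds on the orders along the real exceptional curves.

Let $e_1,\dots,e_r$ generate this ideal and let $f\in\Gamma(L^2)_p$. For large $c$, the section $f+c\sum e_i^2$ is strictly positive at the real points of the fibre. So it is nonnegative in $\widehat A$, and hence a sum of squares. By \eqref{eq:order} the summands are squares of elements of $\Gamma(L)_p\widehat A$. Faithful flatness gives $f\in\Gamma(L)_p^2$. Proposition~\ref{prop:necessary} shows that $p$ is split, and therefore split rational.
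\end{proof}

\subsection{Cylinders and conic bundles}

If $B$ has dimension one, then Theorem~\ref{thm:main} shows that the sums of squares property forces the generic fibre to have genus zero. In the other direction we get:

\begin{theorem}\label{thm:conic}
Let $C$ be a nonsingular integral affine curve with $C(\RR)$ compact and non-empty. Let $\pi\colon Y\to C$ be a projective morphism from a nonsingular surface whose generic fibre is geometrically connected of genus zero. Assume that all components of the fibres over real points are real and that the fibres over non-real points are smooth. Then every affine open subset $V\subseteq Y$ whose complement is a union of real curves has the sums of squares property.

In particular, every element of $\RR[C][y]$ that is nonnegative on $C(\RR)\times\RR$ is a sum of squares.
\end{theorem}

\begin{proof}
Extend $Y$ to a nonsingular projective surface $X$ over the nonsingular completion of $C$. The additional fibres lie over non-real points. So $X$ is a model of $V$ with $X^\circ=Y$ and $B=\RR[C]$. Over $\CC$, the surface $Y$ is obtained from a $\PP^1$-bundle by blowing up points, so $R^1\pi_*\OO_Y=0$. Hence all real points of $C$ are split and all non-real points are multiplicative, and Theorem~\ref{thm:main} applies. For the last statement take $Y=C\times\PP^1$.
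\end{proof}

\subsection{Unbounded regions in the plane}

Adjoining square roots turns statements about surfaces into Positivstellens\"atze for semialgebraic sets. For example, Marshall's theorem \cite{marshall} follows from the cylinder over the circle $x^2+u^2=1$ by averaging over $u\mapsto-u$. The next region has fibres with two ends and a degenerate fibre.

\begin{corollary}
Every $f\in\RR[x,y]$ that is nonnegative on $\{x\ge0,\ y\ge0,\ xy\le1\}$ has a representation
\[
f=\sum_{i,j,k\in\{0,1\}}\sigma_{ijk}\,x^iy^j(1-xy)^k
\]
with sums of squares $\sigma_{ijk}$ in $\RR[x,y]$.
\end{corollary}

\begin{proof}
Let $V$ be the surface $a^2b^2+c^2=1$, let $C$ be the circle $u^2+c^2=1$, and let $Y\subseteq C\times\PP^2$ be defined by $ab=ud^2$ in homogeneous coordinates $[a:b:d]$. This is a nonsingular conic bundle. Its only singular fibres lie over the two real points with $u=0$ and consist of two real lines each. All its fibres over real points have real points. The surface $V$ is the complement in $Y$ of the two real sections given by $d=0$.

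By Theorem~\ref{thm:conic}, $f(a^2,b^2)$ is a sum of squares in $\RR[V]$. This ring is free over $\RR[x,y]$ with basis $a^ib^jc^k$, $i,j,k\in\{0,1\}$, where $a^2=x$, $b^2=y$ and $c^2=1-xy$. Averaging over the eight sign changes of $(a,b,c)$ removes the mixed terms and gives the representation.
\end{proof}

\end{document}
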